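\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{nt}{Remark}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\h}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Mob}{\widetilde{\mathrm{PSU}}}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Traces on operator ideals and the domain of definition of the Godbillon--Vey class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
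We consider the problem of the natural domain of definition of the Godbillon--Vey class of the group of diffeomorphisms of the circle. An operator ideal $I$ containing the smoothing operators defines the group of those homeomorphisms which commute with the Hilbert transform modulo $I$. We prove that the Godbillon--Vey class extends to this group if and only if $I$ does not contain the diagonal operator with entries $n^{-1/2}$. In particular, the class extends beyond the Weil--Petersson group, and it extends to the little H\"older class $C^{1+1/2}$, at the endpoint of the range of Hurder and Katok. We also prove that there is no largest group of homeomorphisms to which the class extends: it extends to each of two explicit groups, but not to the group which they generate.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Godbillon--Vey class and its domain of definition}

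Let $\Diff\subset\Homeo$ be the groups of orientation preserving smooth diffeomorphisms and homeomorphisms of $S^1=\R/\Z$. Homology and cohomology of groups are taken with the discrete topology. The Godbillon--Vey class $\gv\in H^2(\Diff,\R)$ is given, up to normalization, by the Bott--Thurston cocycle \cite{Bo}
\begin{equation}\label{bott}
B(f,g)=\int_{S^1}\beta(f,g),\qquad \beta(f,g)=\log(f'\circ g)\;d\log g'.
\end{equation}

Let $\Diff\subset G\subset\Homeo$ be a subgroup. We say that $\gv$ {\em extends to $G$} if it is the restriction of a class from $H^2(G,\R)$. Since $\R$ is divisible, this means that $\gv$ vanishes on the kernel of $H_2(\Diff,\Z)\to H_2(G,\Z)$. In geometric terms, two smooth flat circle bundles over closed oriented surfaces have the same Godbillon--Vey number whenever they are cobordant with holonomy in $G$.

The Euler class extends to $\Homeo$. The class $\gv$ does not extend even to $C^1$-diffeomorphisms, by a theorem of T.~Tsuboi \cite{Ts1}. The problem of finding its natural domain of definition goes back to \'E.~Ghys and Tsuboi, see \cite{Gh2,Ts3}. The following is known.
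\begin{itemize}
\item Ghys \cite{Gh1} studied extensions to piecewise smooth homeomorphisms.
\item S.~Hurder and A.~Katok \cite{HK} extended $\gv$ to the class $C^{1+\alpha}$ with $\alpha>1/2$. Tsuboi \cite{Ts2} showed that the cocycle is not continuous in the $C^{1+\alpha}$-topology for $\alpha<1/2$.
\item Tsuboi \cite{Ts3} extended $\gv$ to Lipschitz homeomorphisms for which $\log g'$ has bounded $p$-variation, $p<2$.
\item The Fredholm determinant gives an extension to the Weil--Petersson group, see \cite{Se,TT}.
\end{itemize}
These extensions rest on the convergence of an integral or of a trace. We will see that convergence is not the true obstruction.

\subsection{Groups defined by operator ideals}

A quasisymmetric homeomorphism $g$ acts by a bounded operator $U_g$ on the Sobolev space $H^{1/2}(S^1)$ modulo constants. Let $J$ be the operator equal to $1$ on positive and to $-1$ on negative Fourier modes. By an {\em ideal} we mean a two-sided ideal of bounded operators which contains the ideal $\mathcal S$ of operators with rapidly decreasing singular values. Put
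$$
G_I=\{\,g \text{ quasisymmetric} \mid [J,U_g]\in I\,\}.
$$
This is a group containing $\Diff$. For the Hilbert--Schmidt ideal it is the Weil--Petersson group \cite{TT}. In Theorem~\ref{main} we prove that
$$
\gv \text{ extends to } G_I \quad\Longleftrightarrow\quad \diag(n^{-1/2})\notin I .
$$
Thus for the Schatten ideals $\mathcal L^p$ the class extends exactly when $p\le2$. For the Lorentz ideals $\mathcal L^{2,q}$ it extends exactly when $q<\infty$. No continuity or measurability is assumed in the negative statement. It says that some smooth flat bundle with non-zero Godbillon--Vey number bounds with holonomy in $G_I$.

\subsection{The critical H\"older exponent}

In Theorem~\ref{holder} we deduce that $\gv$ extends to the group of $C^1$-diffeomorphisms such that
\begin{equation}\label{little}
|g'(x)-g'(y)|=o(|x-y|^{1/2})\quad\text{uniformly as } |x-y|\to0 .
\end{equation}
This group is the closure of $\Diff$ in the $C^{3/2}$-topology. No rate is required in \eqref{little}, and in particular no condition of Dini type. We do not decide the case in which $o$ is replaced by $O$.

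\subsection{There is no largest domain}

In Theorem~\ref{nolargest} we construct two subgroups of $\Homeo$ such that $\gv$ extends to each of them and does not extend to the subgroup which they generate. So if the natural domain of definition is understood as the largest group to which $\gv$ extends, then it does not exist. This statement does not depend on a choice of a scale of regularity.

\subsection{Determinants and hyperbolic triangles}

For the extension we start from the determinant cocycle, see G.~Segal \cite{Se} and \cite[\S 6.6]{PS}. We replace the usual trace by a trace on $I^2$ supplied by the theorem of K.~Dykema, T.~Figiel, G.~Weiss and M.~Wodzicki \cite{DFWW}. The passage from a trace to a determinant follows P.~de la Harpe and G.~Skandalis \cite{HS}. We compare the result with \eqref{bott} by means of the Lie algebra and the fundamental group, as in \cite[\S 7]{Se} and in the paper of D.~V.~Osipov \cite[\S 9]{Os}.

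For the obstruction we use the two copies of the universal cover of $\mathrm{PSL}(2,\R)$ from W.~Thurston's examples of continuous variation of $\gv$, see \cite{KMM}. From an extension of $\gv$ we construct an additive invariant of sequences of hyperbolic triangles of diameter $O(2^{-j})$. The Bolyai--Gerwien argument shows that it depends only on the areas. It behaves as the sum $\sum_j4^ja_j$, where $a_j$ are the areas, and the sequence $a_j=4^{-j}$ gives a contradiction. Infinite products with disjoint supports, and the passage between degrees two and three, are in the spirit of J.~Mather \cite{Ma1,Ma2} and Tsuboi \cite{Ts1}. For the relation of scissors congruences to group homology see \cite{Du}.

\subsection{Organization of the paper}

In Section~\ref{s2} we estimate singular values of $[J,U_g]$. In Section~\ref{s3} we construct the extension of $\gv$. In Section~\ref{s4} we define a group $G_*$ generated by infinite products of diffeomorphisms. In Section~\ref{s5} we transfer a central extension of $G_*$ to a group of sequences of periodic diffeomorphisms. In Section~\ref{s6} we show that $\gv$ does not extend to $G_*$ and deduce the main theorems.

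\section{Homeomorphisms of the circle and singular values}\label{s2}

\subsection{The block matrix}

We identify $S^1$ with the unit circle by $z=e^{2\pi ix}$. Let $\h=\h_+\oplus\h_-$ be the Hilbert space of series $f=\sum_{n\ne0}f_nz^n$ with $\|f\|^2=\sum|n||f_n|^2$, decomposed by the sign of $n$. Its elements are considered as functions modulo constants. Let $P_\pm$ be the projections, so that $J=P_+-P_-$.

By \cite{NS}, the operator $U_gf=f\circ g^{-1}$, where $g\in\Homeo$, is bounded if and only if $g$ is quasisymmetric. In this case $U_g^{-1}=JU_g^*J$. Write
$$
U_g=\begin{pmatrix}a_g&b_g\\ c_g&d_g\end{pmatrix}.
$$
Then $a_g^*a_g=1+c_g^*c_g$, $a_ga_g^*=1+b_gb_g^*$ and $a_g^*b_g=c_g^*d_g$. Hence $a_g$ is invertible, and the operators
$$
Y_g=a_g^{-1}b_g,\qquad Z_g=c_ga_g^{-1}
$$
have norm less than $1$. With $K_g=U_g^*U_g-1=J(U_g^{-1}JU_g-J)$ we have
\begin{equation}\label{YZ}
Y_g=(2+P_+K_gP_+)^{-1}P_+K_gP_-,\qquad Z_g=-Y_{g^{-1}}^*.
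\end{equation}

For $g\in\Diff$ the operator $U_g^{-1}JU_g-J$ is a constant multiple of
$$
f\longmapsto\int_{S^1}\log\frac{\sin\pi(g(x)-g(y))}{\sin\pi(x-y)}\,df(y).
$$
The kernel is smooth and depends smoothly on $g$. Therefore $\Diff\subset G_{\mathcal S}$. By \eqref{YZ}, $Y_g$ and $Z_g$ are smooth functions on the Lie group $\Diff$ with values in the trace class.

\subsection{Flows of vector fields}

Denote by $\|A\|_{(n)}=s_1(A)+\dots+s_n(A)$ the sum of the $n$ largest singular values. This is a norm, and it is lower semicontinuous in the weak operator topology. Denote by $L_V$ the derivative along a vector field $V$. The first lemma is a standard estimate for Hankel operators, cf.\ \cite{Pe}.

\begin{lemma}\label{hankel}
Let $V=v\,\partial_z$ be a smooth real vector field on $S^1$. Let $\tilde v$ be a Lipschitz extension of $v$ to the unit disk $D$, and let $\bar\partial\tilde v=\mu_0+\mu_1$. Then
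$$
\|[J,L_V]\|_{(n)}\le C\,\bigl(n\|\mu_0\|_\infty+\|\mu_1\|_1\bigr),
$$
where $\|\cdot\|_1$ is taken with respect to the hyperbolic area and $C$ is an absolute constant.
\end{lemma}
\begin{proof}
The two off-diagonal blocks of $L_V$ are complex conjugate. The block $P_-L_VP_+$ is given by the following bilinear form on $\h_+$:
$$
(f,h)\longmapsto\frac1{2\pi i}\oint vf'h'\,dz=\frac1\pi\int_D(\mu_0+\mu_1)f'h'.
$$
We have $\|f\|^2=\frac1\pi\int_D|f'|^2$, so the part with $\mu_0$ has norm at most $\|\mu_0\|_\infty$. We also have $|f'(z)|\le\|f\|/(1-|z|^2)$. So the part with $\mu_1$, which is an integral of forms of rank one, has trace norm at most $\frac1\pi\int_D|\mu_1|(1-|z|^2)^{-2}$.
\end{proof}

The function $|\bar\partial\tilde v|$ and the hyperbolic area do not depend on the holomorphic coordinate, so we may apply the lemma in any such coordinate.

\begin{lemma}\label{flow}
Let $g$ be the time one map of a smooth time dependent vector field $V_t$ such that $\|[J,L_{V_t}]\|_{(n)}\le m_n$ for all $t$ and $n$. Then
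$$
\|U_g^{\pm1}\|\le e^{m_1/2},\qquad \|[J,U_g]\|_{(n)}\le e^{3m_1/2}m_n .
$$
The same holds for a homeomorphism which is a uniform limit of such maps with fixed $m_n$.
\end{lemma}
\begin{proof}
Let $g_t$ be the flow, $W_tf=f\circ g_t$ and $J_t=W_tJW_t^{-1}=W_tW_t^*J$. Then $\|J_t\|=\|W_t\|^2=\|W_t^{-1}\|^2$, and on smooth functions
$$
J_t=J+\int_0^tW_s[L_{V_s},J]W_s^{-1}\,ds .
$$
Gronwall's inequality gives $\|J_t\|\le e^{m_1}$. Hence $\|J_1-J\|_{(n)}\le e^{m_1}m_n$, and it remains to use $[J,U_g]=U_g(J_1-J)$. If $g_k\to g$ uniformly and the norms $\|U_{g_k}\|$ are bounded, then $U_{g_k}\to U_g$ weakly. This gives the last statement.
\end{proof}

An increasing diffeomorphism $g$ of $\R$ is the time one map of the field
\begin{equation}\label{linear}
V_t=(g-\id)\circ g_t^{-1},\qquad g_t=(1-t)\,\id+tg .
\end{equation}

\subsection{Diffeomorphisms of class $C^{3/2}$}

\begin{prop}\label{hprop}
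If $g$ satisfies \eqref{little}, then $s_n([J,U_g])=o(n^{-1/2})$.
\end{prop}
\begin{proof}
First let $h\in\Diff$ and $\|h-\id\|_{C^{3/2}}\le\varepsilon\le1/2$. The fields $v=V_t$ given by \eqref{linear} for $h$ have $C^{3/2}$-norm $O(\varepsilon)$. In the coordinate $x+iy$, where $z=e^{2\pi i(x+iy)}$, take the Beurling--Ahlfors extension
$$
\frac12\int_{-1}^1v(x+sy)\,ds+i\int_0^1\bigl(v(x+sy)-v(x-sy)\bigr)\,ds
$$
and cut it off between $y=1/2$ and $y=1$. Before the cutoff, its $\bar\partial$-derivative is the integral of $v'(x+sy)$ against a bounded function of $s$ with zero mean. Hence $|\bar\partial\tilde v|\le C\varepsilon y^{1/2}$. We split this function at $y=1/n$. Lemmas~\ref{hankel} and~\ref{flow} give
$$
\|U_h^{\pm1}\|\le C,\qquad \|[J,U_h]\|_{(n)}\le C\varepsilon\sqrt n .
$$
By smoothing, this also holds if $h$ is only of class $C^{3/2}$.

By \eqref{little}, the smoothings $g_0$ of $g$ converge to $g$ in $C^{3/2}$. So for every $\varepsilon$ we can write $g=hg_0$ with $h$ as above and $g_0\in\Diff$. Here $\|U_{g_0}\|\le C\|U_g\|$, and $[J,U_{g_0}]$ is of trace class. Therefore
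$$
\limsup_n\, n^{-1/2}\|[J,U_g]\|_{(n)}\le C^2\varepsilon\|U_g\|.
$$
Since $ns_n\le\|\cdot\|_{(n)}$, the proposition follows.
\end{proof}

\section{The determinant cocycle constructed by a trace}\label{s3}

In this section $I$ is an ideal with $\diag(n^{-1/2})\notin I$. Equivalently, $\diag(1/n)\notin I^2$, where $I^2$ is spanned by the products of two elements of $I$.

\subsection{Traces and logarithms}

We use the following result \cite[Theorem~5.6]{DFWW}. Let $A$ be a normal operator from a proper ideal $\mathcal J$, with eigenvalues $\lambda_1,\lambda_2,\dots$ ordered by decreasing modulus. Then $A$ is a finite sum of commutators of elements of $\mathcal J$ with bounded operators if and only if $\diag\bigl((\lambda_1+\dots+\lambda_n)/n\bigr)\in\mathcal J$.

For $\mathcal J=I^2$ this shows that a projection $p$ of rank one is not such a sum. We choose a linear functional $\tau:I^2\to\mathbb C$ which vanishes on these commutators and satisfies $\tau(p)=1$. It is invariant under conjugation by invertible operators.

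If $A\in\mathcal S$ is self-adjoint, then the partial sums of the eigenvalues of $A-(\tr A)p$ decrease rapidly. So the same result gives
\begin{equation}\label{tr}
\tau|_{\mathcal S}=\tr .
\end{equation}

Let $\mathcal U=\{1+A\mid A\in I^2,\ \|A\|<1\}$, and put $\ell(x)=\tau(\log x)$ for $x\in\mathcal U$. The function $\ell$ is not assumed to be continuous.

\begin{lemma}\label{paths}
Let $x_t,y_t,u_t,v_t$ be norm continuous paths in $\mathcal U$, and let $a$ be an invertible operator. If $x_t\,ay_ta^{-1}=u_t\,av_ta^{-1}$, then $\ell(x_t)+\ell(y_t)-\ell(u_t)-\ell(v_t)$ does not depend on $t$.
\end{lemma}
\begin{proof}
For $A,A'\in I^2$ of small norm, the Campbell--Hausdorff series gives
$$
\log(e^Ae^{A'})=A+A'+[A,F]+[A',F']
$$
with bounded $F,F'$. Hence $\ell(xy)=\ell(x)+\ell(y)$ for $x,y$ close to $1$.

For a norm continuous path $x$ of invertible operators from $1+I^2$ put $\Delta(x)=\sum_i\ell(x_{t_i}^{-1}x_{t_{i+1}})$, where $(t_i)$ is a fine partition. By the local additivity of $\ell$, this number does not depend on the partition. By subdividing a homotopy into small squares, we see that it is invariant under homotopies with fixed ends.

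The function $\Delta$ is invariant under conjugation. It is additive for pointwise products, because
$$
(x_sy_s)^{-1}x_ty_t=y_s^{-1}(x_s^{-1}x_t)y_s\cdot y_s^{-1}y_t .
$$
On the segment from $1$ to $x\in\mathcal U$ all the operators commute, so $\Delta=\ell(x)$ there. Since $\mathcal U$ is convex, $\Delta(x)=\ell(x_1)-\ell(x_0)$ for every path in $\mathcal U$. The lemma follows.
\end{proof}

\subsection{The cocycle}

\begin{prop}
The function $D_\tau(f,g)=\operatorname{Im}\ell(1+Y_fZ_g)$ is a $2$-cocycle on $G_I$.
\end{prop}
\begin{proof}
Let $f,g,h\in G_I$, and let $Z=tZ_h$, where $0\le t\le1$. The operator $U_g$ maps the graph of $Z$ to the graph of
$$
Z'=(c_g+d_gZ)(a_g+b_gZ)^{-1}\in I .
$$
The form $\langle J\cdot,\cdot\rangle$ is uniformly positive on the first graph, and hence on the second. So $\|Z'\|<1$. We have $Z'=Z_g$ for $t=0$ and $Z'=Z_{gh}$ for $t=1$.

From $U_{fg}=U_fU_g$ we obtain
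$$
a_{fg}(1+Y_{fg}Z)=a_f(1+Y_fZ')\,a_g(1+Y_gZ).
$$
For $t=0$ this reads $a_{fg}=a_f(1+Y_fZ_g)a_g$. Therefore
$$
(1+Y_fZ_g)\;a_g(1+Y_{fg}Z)a_g^{-1}=(1+Y_fZ')\;a_g(1+Y_gZ)a_g^{-1}.
$$
Lemma~\ref{paths} gives $D_\tau(f,g)+D_\tau(fg,h)=D_\tau(f,gh)+D_\tau(g,h)$.
\end{proof}

\subsection{Comparison with the Bott--Thurston cocycle}

\begin{Th}\label{pos}
If $\diag(n^{-1/2})\notin I$, then $\gv$ extends to $G_I$.
\end{Th}
\begin{proof}
By \eqref{tr}, the restriction of $D_\tau$ to $\Diff$ is the smooth cocycle $\operatorname{Im}\tr\log(1+Y_fZ_g)$. Its Lie algebra cocycle is $\operatorname{Im}\tr(b_Vb_W^*-b_Wb_V^*)$, where $b_V=P_+L_VP_-$. The Lie algebra cocycle of $B$ is $2\int V'W''dx$. Both are continuous and invariant under rotations. So they are determined by their values on the pairs
\begin{equation}\label{VW}
V=\cos(2\pi nx)\,\partial_x,\qquad W=\sin(2\pi nx)\,\partial_x,\qquad n\ge1 .
\end{equation}

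Here $b_W=-ib_V$, and the non-zero singular values of $b_V$ are $\pi\sqrt{m(n-m)}$ with $0<m<n$. Thus the two values are $\pi^2(n^3-n)/3$ and $(2\pi n)^3$. Hence the Lie algebra cocycle of $B-24\pi D_\tau$ takes the value $8\pi^3n$. It is a multiple of the coboundary $\int[V,W]\,dx$.

A smooth central extension of a connected Lie group by $\R$ which is trivial on the Lie algebra comes from a homomorphism $\pi_1\to\R$, see \cite[Theorem~7.12]{Ne}. For $\Diff$ such extensions give the multiples of the Euler class $e$. So $\gv=24\pi[D_\tau]+\nu e$ on $\Diff$ for some $\nu\in\R$. The right hand side is defined on $G_I$.
\end{proof}

\begin{Th}\label{holder}
The class $\gv$ extends to the group of $C^1$-diffeomorphisms satisfying \eqref{little}.
\end{Th}
\begin{proof}
Apply Proposition~\ref{hprop} and Theorem~\ref{pos} to the ideal of operators with $s_n=o(n^{-1/2})$.
\end{proof}

\section{Infinite products of diffeomorphisms}\label{s4}

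\subsection{Admissible sequences and the group $G_*$}

We now identify $S^1$ with $\R\cup\infty$ by a M\"obius map. Sequences are indexed by $j\in\N=\{1,2,\dots\}$. Fix a diffeomorphism $\iota:\R\to(3/4,5/4)$ with $\iota(x)=1+x$ near $0$, and put
$$
\iota_j(x)=2^{-j}\iota(16^{-j}x).
$$
The images of the maps $\iota_j$ are disjoint. For a sequence $g=(g_j)$ of compactly supported homeomorphisms of $\R$, let $\Sigma(g)\in\Homeo$ be equal to $\iota_jg_j\iota_j^{-1}$ on $\iota_j(\R)$ and to the identity elsewhere.

An {\em atom} on a compact interval $Q$ is a smooth vector field $v$ supported in $Q$ with $|v'''|\le|Q|^{-2}$. This notion is invariant under affine maps.

Let $\mathbf c_j$ be the list of numbers which consists of the following three parts:
\begin{enumerate}
\item $4^j$ copies of $2^{-j}$;
\item $j$ copies of $1/j$;
\item $2^k$ copies of $2^{-j-k}$ for every $k\ge0$.
\end{enumerate}
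Denote by $\nu_j(s)$ the number of its terms which are greater than $s$.

\begin{defin}
A sequence $g=(g_j)$ is {\em admissible} if there is $M$ with the following property. For $j\le M$ the map $g_j$ is a compactly supported smooth diffeomorphism. For $j>M$ it is a finite or infinite product of time one maps of smooth time dependent vector fields with disjoint supports. Each of these fields is a finite sum $\sum c_iv_{i,t}$, where $v_{i,t}$ is an atom on $Q_i\subset[-12^j,12^j]$. For each $j>M$, the collection of all these atoms satisfies two conditions:
\begin{itemize}
\item for every $r>0$, each point lies in at most $M$ intervals $Q_i$ with $r\le|Q_i|\le2r$;
\item for every $s>0$, at most $M\nu_j(s)$ of the numbers $|c_i|$ exceed $Ms$.
\end{itemize}
The group $G_*$ is generated by $\Diff$ and by all $\Sigma(g)$ with admissible $g$.
\end{defin}

For a non-empty set $E\subset\N$, let $\psi_E(n)$ be the sum of the $n$ largest terms in the union of the lists $\mathbf c_j$, $j\in E$. Let $I_E$ be the ideal of operators with $\|A\|_{(n)}=O(\psi_E(n))$. It contains the trace class.

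\begin{prop}\label{adm}
If $g$ is admissible and $g_j=\id$ for $j\notin E$, then $\Sigma(g)\in G_{I_E}$.
\end{prop}
\begin{proof}
For large $j$ the map $\iota_j$ is affine on $[-12^j,12^j]$. For each of the remaining $j$ it sends atoms in this interval to bounded multiples of atoms, and distorts lengths by a bounded factor. So, after removing a smooth factor and increasing $M$, we may apply the two conditions to the images of the atoms.

Fix a smooth function $\chi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Extend an atom $v$ on $Q$ to the upper half plane by
$$
\tilde v=\chi(y/|Q|)\,\bigl(v+iyv'-y^2v''/2\bigr).
$$
Then $\bar\partial\tilde v$ is supported in $Q\times[0,2|Q|]$ and is bounded by $C(y/|Q|)^2$. Hence $\|\bar\partial\tilde v\|_1\le C$. By the first condition, the sum of the functions $|\bar\partial\tilde v|$ over all the atoms is at most $CM$.

By the second condition, the sum of the $n$ largest numbers $|c_i|$ is at most $M^2\psi_E(n)$. In Lemma~\ref{hankel} we put the corresponding $n$ terms into $\mu_1$ and the others into $\mu_0$. For the vector field of any finite subproduct of $\Sigma(g)$ we obtain the bound $CM^3\psi_E(n)$. These subproducts converge uniformly to $\Sigma(g)$, and Lemma~\ref{flow} applies.
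\end{proof}

\begin{lemma}\label{psi}
We have $\psi_\N(n)=O(\sqrt n)$. If $E\cap(m,8^m]=\emptyset$ for infinitely many integers $m$, then $\diag(n^{-1/2})\notin I_E$.
\end{lemma}
\begin{proof}
The first statement follows from $\sum_j\nu_j(s)=O(s^{-2})$.

Let $E\cap(m,8^m]=\emptyset$. The terms of the first two parts with $j\le m$ have sum $O(2^m)$. The terms of the third part with $k\le3m$ have sum at most $3m+1$. All the other terms are at most $8^{-m}$. Hence $\psi_E(16^m)=O(2^m)$. On the other hand, $\|\diag(n^{-1/2})\|_{(16^m)}\ge4^m$.
\end{proof}

\subsection{Examples}

Let $\mathcal P$ be the group of sequences of smooth diffeomorphisms of $\R$ such that
$$
\sup_j\,2^j\|g_j^{\pm1}-\id\|_{C^3(\R)}<\infty .
$$

\begin{lemma}\label{ex}
The following sequences are admissible.
\begin{enumerate}
\item[(a)] A sequence $g\in\mathcal P$ such that $g_j$ is supported in $[-R4^j,R4^j]$ for some fixed $R$.
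\item[(b)] The time one maps of the fields $t_j\chi(x/8^j)$ with $t_j=O(4^j)$, and those of the fields $t_j\chi(x/(R4^j))$ with $t_j=O(1)$.
\item[(c)] The time one maps of the fields
$$
\frac{\log\delta}{j}\sum_{m=1}^j(x-p_j)\,\chi\Bigl(\frac{x-p_j}{2^mr_j}\Bigr),\qquad 0<\delta<1,\quad p_j=O(4^j),\quad 0<r_j=O(5^j).
$$
\end{enumerate}
In case (c), the $j$-th map is supported in $|x-p_j|\le2^{j+1}r_j$. On $|x-p_j|\le2r_j$ it is the homothety with center $p_j$ and ratio $\delta$.
\end{lemma}
\begin{proof}
In (a), a partition of unity splits the field \eqref{linear} into $O(4^j)$ atoms on intervals of length $2$, with coefficients $O(2^{-j})$. In (b) there is one atom, with coefficient $O(2^{-j})$. In (c) there are $j$ atoms, on intervals whose lengths double, with coefficients $O(1/j)$.
\end{proof}

\section{Periodic sequences and a crossed module}\label{s5}

\subsection{The groups $\Gamma$, $\E$ and $N$}

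Consider the disk $D$ as the hyperbolic plane of curvature $-1$ with center $o$. Let $X$ be the set of sequences $x=(x_j)$ in $D$ with $d(o,x_j)=O(2^{-j})$. All geometric constructions in $X$ are made for each $j$ separately.

Let $\Mob$ be the universal cover of $\mathrm{PSU}(1,1)$. For $n=1,2$ the covering $x\mapsto e^{2\pi inx}$ gives a faithful action $\pi_n$ of $\Mob$ on $\R$, commuting with $x\mapsto x+1$. The rotation about $o$ through the angle $\alpha$ acts as the translation by $\alpha/(2\pi n)$.

For $x,y\in D$ let $t(x,y)\in\Mob$ be the transvection from $x$ to $y$ along the geodesic, lifted along its one-parameter subgroup. For $x,y\in X$ put $t_n(x,y)=\pi_n(t(x,y))\in\mathcal P$.

Let $\Lambda\subset\mathcal P$ be generated by all $t_1(x,y)$ and $t_2(x,y)$. Let $\RR$ be the group of bounded sequences of translations of $\R$. It normalizes $\Lambda$, and we put
$$
\Gamma=\Lambda\rtimes\RR .
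$$

The subgroup $\Gamma^n$ generated by $\RR$ and by all $t_n(x,y)$ acts on $X$ through $\pi_n$. It induces every sequence of orientation preserving isometries which maps $o$ into $X$. The stabilizer of $o$ lies in the Abelian group
$$
\mathcal K=\{(\lambda,r)\in\Gamma\mid \text{all }\lambda_j\text{ are translations}\}.
$$
Let $r_n\in\RR$ be the constant translation by $1/(2n)$. It acts on $X$ as the half-turn about $o$. Put $r_{n,x}=gr_ng^{-1}$, where $g\in\Gamma^n$ and $go=x$. This does not depend on $g$.

Conjugation by $r_{n,x}$ inverts $t_n(x,y)$. If $m$ is the midpoint of $[x,y]$, then $t_n(x,y)=[t_n(x,m),r_{n,x}]$. Hence
\begin{equation}\label{perf}
\Lambda=[\Lambda,\Gamma].
\end{equation}

\begin{defin}
The group $\E\subset\mathcal P$ consists of the sequences $g$ for which there are real numbers $C$ and $k_1<\dots<k_m$ and elements $\lambda^1,\dots,\lambda^m\in\Lambda$ such that for all $j$ and $0\le i\le m$
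$$
g_j(x)=\lambda^i_j(x)\quad\text{if}\quad k_i4^j+C\le x\le k_{i+1}4^j-C .
$$
Here $k_0=-\infty$, $k_{m+1}=+\infty$ and $\lambda^0=1$. The group $N$ is the kernel of the homomorphism $q:\E\to\Lambda$, $q(g)=\lambda^m$. The normal subgroup $N_0\subset N$ consists of the sequences for which all $\lambda^i$ can be taken equal to $1$.
\end{defin}

Let $\zeta$ be a smooth function equal to $0$ for $x\le0$ and to $1$ for $x\ge1$. For $\lambda\in\Lambda$ and $k\in\R$, multiply the field \eqref{linear} of $\lambda_j$ by $\zeta(x-k4^j)$. The time one maps form an element $\lambda_{[k}\in\E$ with $q(\lambda_{[k})=\lambda$. So $q$ is surjective.

For $k<l$ put $\lambda_{[k,l]}=\lambda_{[k}\,(\lambda_{[l})^{-1}$. The map $\lambda\mapsto\lambda_{[k,l]}$ is an $\RR$-equivariant homomorphism $\Lambda\to N/N_0$. The images of these homomorphisms generate $N/N_0$. By Lemma~\ref{ex}(a), $\Sigma$ embeds $N$ into $G_*$.

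\subsection{Locality}

Put $\Omega_R=\bigcup_j\iota_j([-R4^j,R4^j])$. Let $G(R)\subset G_*$ be the subgroup of elements which are the identity outside $\Omega_R$.

\begin{prop}\label{local}
For every $g\in N$ we have $\Sigma(g)\in[G(R),G(R)]$ for all large $R$.
\end{prop}
\begin{proof}
The elements with this property form a subgroup $N'\subset N$.

{\em Step 1.} The group $\Diff_c(\R)$ of compactly supported smooth diffeomorphisms is perfect \cite{Th,Ep}. So $N'$ contains the sequences from $N$ with finitely many non-trivial terms.

{\em Step 2.} We show that $N_0\subset N'$. By Step~1 we may discard finitely many terms. So we may assume that $g_j$ is supported in $Q=[k4^j-C,k4^j+C]$ and is trivial for small $j$. We omit the index $j$.

Let $\eta_0,\eta_1$ be the homotheties with ratio $1/3$ and centers $k4^j\mp3C$. For a word $w=i_1\dots i_s$ in the letters $0,1$ put $\eta_w=\eta_{i_1}\cdots\eta_{i_s}$. The intervals $\eta_w(Q)$ are the closures of the gaps of a Cantor set, so they are disjoint.

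Define $g_w$ as the flow of the field \eqref{linear} over a time interval of length $2^{-s}$, as follows. For the empty word the interval is $[0,1]$. For $0w$ and $1w$ the intervals are the second and the first half of the interval for $w$. Then $g_w=g_{0w}g_{1w}$. Put
$$
u^i=\prod_w\eta_w\,g_{iw}\,\eta_w^{-1},\qquad i=0,1.
$$
The words of length $s$ contribute $2^s$ atoms with coefficients $O(2^{-j-s})$. Hence $u^0$ and $u^1$ are admissible. We have
$$
u^0u^1=\prod_w\eta_wg_w\eta_w^{-1}=g\cdot\eta_0u^0\eta_0^{-1}\cdot\eta_1u^1\eta_1^{-1}.
$$
By Lemma~\ref{ex}(c) with $r_j=3C$, we can replace $\eta_i$ in this identity by admissible sequences supported in $|x|=O(4^j)$. Thus $\Sigma(g)$ is trivial in the abelianization of $G(R)$ for large $R$.

{\em Step 3.} By \eqref{perf}, the group $N/N_0$ is generated by commutators $[u,v]$ and $[u,r]$ with $u,v\in N$ and $r\in\RR$. By the second case of Lemma~\ref{ex}(b), we can replace $r$ here by an admissible sequence supported in $|x|=O(4^j)$. Hence $N'=N$.
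\end{proof}

\subsection{The class on $\Gamma$}

{\em From here until Theorem~\ref{neg} we assume that $\gv$ extends to $G_*$.} Let $\widehat G\to G_*$ be a corresponding central extension by $\R$.

A group acts on its central extension by conjugation. We will use the following fact.
\begin{equation}\label{fix}
\text{If $y$ commutes with a subgroup $H$, then $y$ fixes the lifts of $[H,H]$.}
\end{equation}
Indeed, $h\mapsto y\hat hy^{-1}\hat h^{-1}$ is a homomorphism $H\to\R$.

Let $S$ be the shift: $(Sg)_1=1$ and $(Sg)_{j+1}=g_j$. It is an endomorphism of $\Gamma$, $\E$ and $N$. It also acts on $X$, with $(Sx)_1=o$.

Let $\Lambda_1\subset\Lambda$ consist of the sequences which are trivial for $j>1$, and put $\Gamma_1=\Lambda_1\rtimes\RR$. Let $\widetilde\Diff$ be the group of diffeomorphisms of $\R$ commuting with $x\mapsto x+1$. Formula \eqref{bott} defines $B$ on this group. Define $p:\Gamma_1\to\widetilde\Diff$ by taking the composition of the first terms.

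\begin{prop}\label{phi}
There is $\phi\in H^2(\Gamma,\R)$ such that $S^*\phi=4\phi$ and $\phi|_{\Gamma_1}=\pm4\,p^*[B]$.
\end{prop}
\begin{proof}
{\em Step 1.} Let $T$ be the sequence of translations $x\mapsto x+4^j$. It normalizes $\E$ and commutes with $\Lambda$. Put $\A=\E\rtimes(\RR\times\langle T\rangle)$, so that $\A/N=\Gamma\times\Z$.

An element $\alpha\in\A$ gives a sequence of diffeomorphisms $\alpha_j$. For every $R$ there is $\tilde\alpha\in G_*$ such that
$$
\tilde\alpha\iota_j=\iota_j\alpha_j\quad\text{on }[-R4^j,R4^j]\text{ for all }j.
$$
For $\alpha\in\E$ take $\Sigma(\alpha\,(q(\alpha)_{[l})^{-1})$ with large $l$. For translations use the first case of Lemma~\ref{ex}(b), changing finitely many terms. For a product, take the product of such elements with suitable radii.

Let $\widehat N\subset\widehat G$ be the preimage of $\Sigma(N)$. For $\hat g\in\widehat N$ put ${}^\alpha\hat g=\tilde\alpha\hat g\tilde\alpha^{-1}$, where $R$ is large. Two choices of $\tilde\alpha$ differ by an element which is the identity on $\Omega_R$, and so commutes with $G(R)$. By Proposition~\ref{local} and \eqref{fix}, the result does not depend on the choice.

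Hence $\A$ acts on $\widehat N$, and its subgroup $N$ acts by conjugation. So $\widehat N\to\A$ is a crossed module with kernel $\R$ and cokernel $\Gamma\times\Z$. It has a class $\theta\in H^3(\Gamma\times\Z,\R)$, which is natural for morphisms of crossed modules \cite[IV.5]{Br}. We define $\phi$ as the slant product of $\theta$ with the generator $T$ of $H_1(\Z)$.

{\em Step 2.} By Lemma~\ref{ex}(c) with $r_j=5^j$, for every $R$ there is an admissible $h$ with $h_j(x)=x/16$ on $[-R4^j,R4^j]$. Let $\gamma\in G_*$ be $\Sigma(h)$ followed by the M\"obius map $x\mapsto x/2$. Then $\gamma\iota_j=\iota_{j+1}$ on these intervals.

As in Step~1, the formula $\hat g\mapsto\gamma\hat g\gamma^{-1}$ with large $R$ defines an endomorphism of $\widehat N$. It covers $S$ and is the identity on $\R$. Extend $S$ to a homomorphism $\E\rtimes(\RR\times\langle T^4\rangle)\to\A$ by $T^4\mapsto T$. The elements $\gamma\tilde\alpha$ and $\widetilde{S\alpha}\,\gamma$ agree on any given $\Omega_R$ when the radii in their construction are large. By the same argument, we obtain a morphism of crossed modules.

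Thus $(S\times\id)^*\theta=(\id\times4)^*\theta$, which gives $S^*\phi=4\phi$.

{\em Step 3.} Let $\E_1\subset\E$ consist of the sequences which are trivial for $j>1$. Put $\A_1=\E_1\rtimes(\RR\times\langle T\rangle)$ and $N_1=N\cap\E_1=\Diff_c(\R)$. The restriction of $\theta$ to $\Gamma_1\times\Z$ is the class of $\widehat N_1\to\A_1$.

The extension $\widehat N_1$ is given by the cocycle $\int_\R\beta$. Indeed, $\beta$ is the $\cup$-product of the $1$-cocycles $\log g'$ and $d\log g'$, and a change of coordinate changes them by coboundaries.

For $f,g\in\A_1$, compute $\beta(f,g)$ from the first terms. This form vanishes near $-\infty$. Near $+\infty$ it equals the periodic form $\beta(\bar f,\bar g)$, where $\bar f,\bar g\in\widetilde\Diff$ are the germs at $+\infty$. For a large integer $n$ put
$$
\widetilde B(f,g)=\int_{-\infty}^n\beta(f,g)-nB(\bar f,\bar g).
$$
The identity $\beta(g,h)-\beta(fg,h)+\beta(f,gh)=h^*\beta(f,g)$ gives
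$$
\delta\widetilde B(f,g,h)=\vartheta(\bar f,\bar g,\bar h),\qquad\text{where}\quad\vartheta(\bar f,\bar g,\bar h)=\int_0^{\bar h(0)}\beta(\bar f,\bar g).
$$

The function $\vartheta$ vanishes when one of its arguments is $1$. Therefore the product
$$
(f,s)(g,s')=(fg,\,s+s'+\widetilde B(f,g))
$$
on $\A_1\times\R$ is associative whenever one of the three factors lies in $\widehat N_1=N_1\times\R$. So conjugation by $(f,0)$ is an automorphism of $\widehat N_1$. It agrees with the action from Step~1, because $N_1$ is perfect and a lift which fixes $\R$ is therefore unique.

Choose a section $\sigma$ of $\A_1\to\Gamma_1\times\Z$, and define $\hat n(u,v)\in\widehat N_1$ by
$$
(\sigma u,0)(\sigma v,0)=\hat n(u,v)\,(\sigma(uv),0).
$$
The standard $3$-cocycle of the crossed module, computed from $\hat n$, is the defect of associativity of our product. So it equals $\pm\vartheta$. Since $\bar T$ is the translation by $4$, the slant product is, up to sign,
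$$
\vartheta(\bar T,\bar f,\bar g)-\vartheta(\bar f,\bar T,\bar g)+\vartheta(\bar f,\bar g,\bar T)=4B(\bar f,\bar g).
$$
\end{proof}

\section{Hyperbolic triangles and the obstruction}\label{s6}

\subsection{An invariant of sequences of triangles}

Let $\rho$ be the involution of $\Gamma$ induced by the reflection $x\mapsto-x$ of $\R$. On $X$ it corresponds to complex conjugation. It commutes with $S$, and $\rho^*B=-B$.

Let $\widehat\Gamma$ be the central extension with the class $\phi-\rho^*\phi$. By construction and by Proposition~\ref{phi}, there are:
\begin{itemize}
\item a lift $\hat\rho$ of $\rho$ which acts on $\R$ by $-1$;
\item a lift $\widehat S$ of $S$ which acts on $\R$ by $4$;
\item a lift $\hat p:\widehat\Gamma|_{\Gamma_1}\to\mathrm{Vir}$ of $p$ which is injective on $\R$.
\end{itemize}
Here $\mathrm{Vir}=\widetilde\Diff\times\R$ is the extension given by $B$.

The preimage $\widehat{\mathcal K}$ of $\mathcal K$ is Abelian. Indeed, $\rho$ inverts $\mathcal K$, so the bimultiplicative commutator pairing on $\mathcal K$ is equal to its own negative.

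Since $r_{n,x}$ inverts $t_n(x,y)$, there is a unique lift $\hat t_n(x,y)\in\widehat\Gamma$ which is inverted by $r_{n,x}$. By uniqueness, these lifts are equivariant for $\Gamma^n$ and for $\hat\rho$, and $\hat t_n(x,x)=1$.

They are also equivariant for $\widehat S$. Indeed, $S(r_{n,x})$ and $r_{n,Sx}$ differ by an element of $\RR$ which is trivial for $j>1$. This element commutes with $S\Gamma$. By \eqref{perf} and \eqref{fix}, it fixes the lifts of $S\Lambda$.

For $x,y,z\in X$ choose $g\in\Gamma^n$ with $go=x$, and put
$$
h_n(x,y,z)=g^{-1}\,\hat t_n(z,x)\,\hat t_n(y,z)\,\hat t_n(x,y)\,g\ \in\widehat{\mathcal K}.
$$
This does not depend on $g$. Let $a=(a_j)$ be the sequence of signed areas of the triangles $(x_j,y_j,z_j)$. By the Gauss--Bonnet formula, $h_n$ is a lift of the element of $\Lambda$ given by the translations by $\pm a_j/(2\pi n)$, with a universal sign. Therefore
$$
\Phi(x,y,z)=h_2(x,y,z)^2\,h_1(x,y,z)^{-1}
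$$
lies in the central subgroup $\R$, which we write additively.

We call elements of $X$ {\em collinear} if for every $j$ their $j$-th terms lie on a geodesic.

\begin{prop}\label{Phi}
The function $\Phi:X^3\to\R$ has the following properties.
\begin{enumerate}
\item It takes equal values on triples which are congruent by a sequence of orientation preserving isometries.
\item It vanishes on collinear triples.
\item It is alternating, and $\Phi(y,z,w)-\Phi(x,z,w)+\Phi(x,y,w)-\Phi(x,y,z)=0$.
\item $\Phi(Sx,Sy,Sz)=4\,\Phi(x,y,z)$.
\item If $x_j=y_j=z_j=o$ for $j>1$, and $a_1\ne0$, then $\Phi(x,y,z)\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
Items 1 and 4 follow from the equivariance of $\hat t_n$.

A collinear triple is congruent to a triple on the real diameter. For such a triple $h_n$ lies in $\R$ and is fixed by $\hat\rho$. So $h_n$ is trivial, which proves item~2. In particular, $\hat t_n(y,x)=\hat t_n(x,y)^{-1}$.

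For each $x$ choose a lift $\hat g_x$ of an element of $\Gamma^n$ which maps $o$ to $x$. Then $h_n$ is the coboundary of the alternating cochain $\hat g_y^{-1}\hat t_n(x,y)\hat g_x$, which has values in the Abelian group $\widehat{\mathcal K}$. This proves item~3.

We prove item~5. All the elements involved can be taken over $\Gamma_1$. The group $\Mob$ is simply connected and semisimple, so $\pi_n$ lifts to a smooth homomorphism $\sigma_n:\Mob\to\mathrm{Vir}$. A half-turn about $x_1$ inverts $\sigma_n(t(x_1,y_1))$. Hence $\hat p(\hat t_n(x,y))=\sigma_n(t(x_1,y_1))$.

The fields \eqref{VW} have the bracket $\pm2\pi n\,\partial_x$, and the Lie algebra cocycle of $B$ takes the value $(2\pi n)^3$ on them. Also, $B$ vanishes on translations. So $\sigma_n$ lifts the translation by $s$ with the central coordinate $\pm4\pi^2n^2s$, where the sign does not depend on $n$. Therefore
$$
\hat p(\Phi(x,y,z))=\pm4\pi^2\Bigl(2\cdot4\cdot\frac{a_1}{4\pi}-\frac{a_1}{2\pi}\Bigr)=\pm6\pi a_1\ne0 .
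$$
\end{proof}

\subsection{Dependence on the area}

The next proposition is the Bolyai--Gerwien argument, with a number of pieces which does not depend on $j$.

\begin{prop}\label{area}
The number $\Phi(x,y,z)$ depends only on the sequence $a$ of signed areas.
\end{prop}
\begin{proof}
By item~3 of Proposition~\ref{Phi}, $\Phi$ extends additively to closed polygons $[x^1,\dots,x^k]$ in $X$, considered as $1$-cycles. By item~2, a vertex which is collinear with its neighbours can be omitted. Denote by $s_m$ the point reflection of $D$ in $m$.

{\em Step 1.} Let $m$ and $l$ be the midpoints of $[x,z]$ and $[z,y]$. The isometry $u=s_ls_m$ equals $t(z,y)t(x,z)$. Hence $t(y,x)u$ is the rotation about $x$ through $\pm a$. Since $|a_j|<\pi$, for fixed $x$ and $y$ the data $u$ and $a$ determine each other.

Let $v\in X$ be collinear with $m$ and $l$, and put $w=s_mv$. Then
$$
\Phi(x,y,z)=\Phi[x,y,l,w,m]+\Phi(w,l,z)+\Phi(w,z,m).
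$$
We apply $s_l$ to the second term and $s_m$ to the third. The triangles become $(uv,l,y)$ and $(v,x,m)$. The five elements $uv,l,w,m,v$ are collinear, so
\begin{equation}\label{lexell}
\Phi(x,y,z)=\Phi[x,y,uv,l,w,m,v]=\Phi[x,y,uv,v].
\end{equation}

Suppose that $(x,y,z')$ has the same areas, and let $m',l'$ be its midpoints. It has the same $u$. If $u_j\ne1$, then the four midpoints lie on the axis of $u_j$. If $u_j=1$, then $m_j=l_j$ and $m'_j=l'_j$. So $m,l,m',l'$ are collinear. Formula \eqref{lexell} with $v=m$, applied to both triangles, gives $\Phi(x,y,z)=\Phi(x,y,z')$.

{\em Step 2.} Let $C$ be so large that $d(x_j,z_j)\le C2^{-j}$. Move $m_j$ and $l_j$ by a common transvection along a geodesic through them, until $d(x_j,m'_j)=C2^{-j-1}$. This does not change $u$. So for $z'=s_{m'}x\in X$ the triangle $(x,y,z')$ has the same areas, and by Step~1 the same $\Phi$. Moreover, $d(x_j,z'_j)=C2^{-j}$.

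Given two triples with equal areas, we do this to both with the same $C$. After a congruence they have a common side, and Step~1 applies again.
\end{proof}

\subsection{The main theorems}

\begin{Th}\label{neg}
The class $\gv$ does not extend to $G_*$.
\end{Th}
\begin{proof}
Suppose that it extends. By Proposition~\ref{area} we can write $\Phi=F(a)$. The function $F$ is defined on all non-negative sequences $a_j=O(4^{-j})$, since these are the areas of isosceles right triangles with vertices in $X$. We can cut a triangle from a vertex into two triangles with prescribed areas. So $F$ is additive, by items 2 and 3 of Proposition~\ref{Phi}.

Take $a_j=4^{-j}$, and write $a=a'+a''$, where $a'=(1/4,0,0,\dots)$. The shift of $a$ is $4a''$. By item~4,
$$
4F(a')+4F(a'')=4F(a)=F(4a'')=4F(a'').
$$
Hence $F(a')=0$. This contradicts item~5.
\end{proof}

\begin{Th}\label{main}
Let $I$ be a two-sided ideal containing $\mathcal S$. The class $\gv$ extends to $G_I$ if and only if $\diag(n^{-1/2})\notin I$.
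\end{Th}
\begin{proof}
One direction is Theorem~\ref{pos}. Suppose that $\diag(n^{-1/2})\in I$. Then $I$ contains all operators with $s_n=O(n^{-1/2})$, so $I\supset I_\N$ by Lemma~\ref{psi}. By Proposition~\ref{adm} we have $G_*\subset G_I$, and Theorem~\ref{neg} applies.
\end{proof}

\begin{Th}\label{nolargest}
There are two subgroups of $\Homeo$ containing $\Diff$ such that $\gv$ extends to each of them and does not extend to any subgroup containing both. In particular, there is no largest subgroup of $\Homeo$ to which $\gv$ extends.
\end{Th}
\begin{proof}
Put $m_0=1$ and $m_{i+1}=8^{m_i}$. Let $E\subset\N$ be the union of the intervals $(m_i,m_{i+1}]$ with even $i$, and let $E'$ be its complement. By Lemma~\ref{psi} and Theorem~\ref{pos}, the class $\gv$ extends to $G_{I_E}$ and to $G_{I_{E'}}$.

An admissible sequence is the product of its parts indexed by $E$ and by $E'$. By Proposition~\ref{adm}, any subgroup containing both groups contains $G_*$. It remains to apply Theorem~\ref{neg}.
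\end{proof}

\begin{nt}\em
Homology commutes with increasing unions of groups. So, by Zorn's lemma, every group to which $\gv$ extends lies in a maximal such group. Theorem~\ref{nolargest} shows that there is more than one maximal domain of definition.
\end{nt}

\end{document}
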